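\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}
\allowdisplaybreaks

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sfm}{\mathsf{m}}
\newcommand{\del}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\re}{\operatorname{Re}}
\DeclareMathOperator*{\mean}{mean}

\begin{document}

\title[Minimizers asymptotic to complex cones]{Entire area-minimizers asymptotic to a complex cone of high degree are algebraic}
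\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bC\subset\C^{k+1}$, $k\geq2$, be a complex hypersurface cone of degree $d\geq 2$ with an isolated singularity. We prove that all entire area-minimizing currents in $\C^{k+1}$ with tangent cone $\bC$ at infinity are complex algebraic if and only if $d\geq k$. Thus algebraicity holds for every such cone in $\R^6$, and first fails in $\R^8$. The main new tool is a superharmonicity property of the area of competitors modeled on the smoothings of $\bC$.
\end{abstract}

\maketitle

Complex subvarieties minimize area in every dimension, but most converses to this fact concern surfaces. We study the following form of the converse in higher dimensions.

\begin{question}\label{q}
If an entire area-minimizing current has a complex tangent cone at infinity, must it be complex?
\end{question}

For surfaces in $\R^4$ the answer is known. Micallef \cite{Mi} proved that complete, oriented, parabolic, stable minimal surfaces in $\R^4$ are holomorphic, and Li--Wu--Zhou \cite{LWZ} have removed parabolicity. Edelen--Franco Reyna--Minter \cite{EFM1} deduced from Micallef's theorem that entire minimizing surfaces in $\R^4$ with quadratic area growth are algebraic. In \cite{EFM2} they proved algebraicity for surfaces in any codimension when the tangent cone at infinity has multiplicity one or density two. They also proved a result valid in every dimension $n$: a minimizer which approaches a calibrated current faster than $|x|^{-(n-2)/2}$ is calibrated. Lee \cite{Le} used a related argument for currents asymptotic to a pair of $n$-planes.

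A tangent cone only gives convergence at the rate $o(|x|)$. For a union of planes the gap between the two rates is easy to close, because planes carry very few Jacobi fields of sublinear growth. The Simon--Solomon classification \cite{SS} of minimal hypersurfaces asymptotic to a quadratic cone likewise rests on the fact that all the relevant Jacobi fields are geometric. When there are other Jacobi fields one expects other minimizers, and for hypersurfaces these were constructed by Chan \cite{Ch}. Complex cones often carry non-holomorphic Jacobi fields of sublinear growth, so neither approach gives a positive answer to Question \ref{q}.

We answer Question \ref{q} for every complex hypersurface cone with an isolated singularity. Throughout, $k\geq2$, $P$ is a homogeneous polynomial of degree $d\geq2$ on $\C^{k+1}$ whose only critical point is $0$, and $\bC=\llbracket\{P=0\}\rrbracket$. An \emph{entire minimizer asymptotic to $\bC$} is an area-minimizing integral $2k$-current $T$ in $\C^{k+1}$, with $\del T=0$ and finite density at infinity, such that $(1/R_i)_\#T\to\bC$ for some sequence $R_i\to\infty$. Its density at infinity is $d$.

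\begin{theorem}\label{thm:main}
If $d\geq k$, then every entire minimizer asymptotic to $\bC$ has the form
\[
T=\llbracket\{z\in\C^{k+1}:P(z)+Q(z)=0\}\rrbracket
\]
for a holomorphic polynomial $Q$ of degree less than $d$.
\end{theorem}

Each of these currents is minimizing and asymptotic to $\bC$, so this is a complete classification. No regularity, topological condition or rate of convergence is assumed. By B\'ezout's theorem, it follows that $T$ has at most $(d-1)^{k+1}$ singular points. In lower degree the conclusion fails for every cone.

\begin{theorem}\label{thm:sharp}
If $2\leq d<k$, then there is an entire minimizer asymptotic to $\bC$ whose support is not a complex subvariety for any constant orthogonal complex structure on $\R^{2k+2}$.
\end{theorem}

\begin{cor}
An entire area-minimizing $4$-current in $\R^6$ which is asymptotic to the multiplicity-one cone over a smooth projective plane curve is a complex algebraic surface. In $\R^8$ there is a non-holomorphic entire area-minimizing $6$-current asymptotic to $\{z_1^2+z_2^2+z_3^2+z_4^2=0\}$.
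\end{cor}

Theorem \ref{thm:main} is a global statement. For $k\leq d<2k-3$, every $\bC$ has non-holomorphic Jacobi fields of sublinear growth, and they integrate to non-holomorphic minimal ends (see Section \ref{sec:low}). The theorem says that none of these ends belongs to an entire minimizer.

The range $d<k$ is exactly the range in which $\bC$ is strictly stable. Strict stability of complex cones was studied by Dimler--Lee \cite{DL} and Dimler \cite{Di}, and we claim no novelty for this criterion. We do not treat cones with higher multiplicity, higher codimension or non-isolated singularities. In particular, we do not address the conjecture of \cite{EFM2} on surfaces.

\vspace{3mm}

\textbf{Outline of the Proof:} Let $d\geq k$. The smoothings $Z_t=\{P=t\}$ approach $\bC$ so quickly that they can be joined to it near infinity at arbitrarily small cost in area. We therefore compare $T$, at a very large scale, with perturbations of all the $Z_t$. This avoids any analysis of the singularities of $T$.

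\emph{Step 1.} At a large scale $T$ is described by a Jacobi field $v$ on $\bC$. Let $e(t)$ be the least renormalized $\dbar$-energy of a function on $Z_t$ with the asymptotics of $v$, and let $v_t$ be a minimizer. In Sections \ref{sec:lap} and \ref{sec:lin} we prove
\begin{equation}\label{eq:intro}
\del_t\del_{\bar t}\,e(t)\leq-\int_{Z_t}\frac{|\nabla''\dbar v_t|^2}{|\del P|^4}\,d\mathcal{H}^{2k},
\end{equation}
where $\nabla''$ is the $(0,1)$-part of the covariant derivative. Taking the trace of a second variation over a complex line is an idea of Lawson--Simons \cite{LS}, also used in \cite{Mi}, and \eqref{eq:intro} can be viewed as a higher-dimensional version of Micallef's stability inequality. In higher dimensions an extra term of the wrong sign appears. We remove it with an $L^2$ vanishing theorem.

\emph{Step 2.} Since $T$ is minimizing, the circular means of $e$ are bounded below. A superharmonic function on $\C\setminus\{0\}$ with this property is harmonic, so the right side of \eqref{eq:intro} vanishes. We deduce that $v$ comes from a rotation and a change of polynomial. By iteration, $T$ approaches an algebraic hypersurface faster than any power of $|z|$, and the calibration theorem of \cite{EFM2} applies (Section \ref{sec:high}). When $d=k$ we must first exclude logarithmic convergence (Section \ref{sec:border}).

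Theorem \ref{thm:sharp} is proved in Section \ref{sec:low}. The functions $\bar z_i$ serve as test functions for an eigenvalue problem on the link and give a non-holomorphic Jacobi field. We realize this field by a limit of solutions of Plateau problems.

\section{Preliminaries}\label{sec:prelim}

We set
\[
N=k+1,\qquad \kappa=k-d,\qquad r=|z|,\qquad A=\{1\leq r\leq4\}.
\]
We also write $\bC$ for the support of the cone, $\bC^*=\bC\setminus\{0\}$, and $\Sigma=\bC\cap\del B_1$. Write $\del_i=\del/\del z_i$, $\del_{\bar i}=\del/\del\bar z_i$, $P_i=\del_iP$ and $|\del P|^2=\sum|P_i|^2$. Repeated indices are summed. The polynomial $P$ is irreducible, and $P_1,\dots,P_N$ is a regular sequence. In particular $\bC^*$ is connected and the $P_i$ are linearly independent on any open subset of it.

Functions are complex valued, and $f=O_\infty(r^a)$ means $|\nabla^mf|\leq c_mr^{a-m}$ for all $m$ and all large $r$. The letter $c$ denotes a positive constant which may change from line to line.

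Fix a smooth non-increasing $\psi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\psi_R=\psi(r/R)$ and $\chi_l=\psi_{2^{l+1}}-\psi_{2^l}$, so that $\spt\chi_l\subset2^lA$. Limits involving $\psi_R$ are taken along powers of $2$. For integers $M,M'\geq1$ put
\[
\zeta_{M,M'}=\psi\big(1+(\log_2r-M)/M'\big).
\]
This equals $1$ for $r\leq2^M$, vanishes for $r\geq2^{M+M'}$, and satisfies $r^m|\nabla^m\zeta_{M,M'}|\leq c_m/M'$ for $m\geq1$.

\subsection{The level sets of $P$}

On $Z_t=\{P=t\}$ we use the measure $d\mu=|\del P|^{-2}d\mathcal H^{2k}$. On $\bC^*$ it is $r^{2\kappa+1}dr$ times a measure on $\Sigma$. For $f\in C_c^\infty$ set
\[
I[f](t)=\int_{Z_t}f\,d\mu .
\]
This is smooth for $t\neq0$, and also at $t=0$ if $0\notin\spt f$. The coarea formula reads $\int f\,\varphi(P)=\int_\C I[f]\,\varphi$. Integrating by parts gives, for compactly supported $U$,
\begin{equation}\label{eq:dI}
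\del_tI[U^jP_j]=I[\del_jU^j],\qquad \del_{\bar t}I[U^j\overline{P_j}]=I[\del_{\bar j}U^j].
\end{equation}
If $f$ is supported in $RA$ and $|\nabla^mf|\leq c_mR^{b-m}$ for all $m$, then by scaling
\begin{equation}\label{eq:scale}
|\nabla_t^mI[f]|\leq cR^{\,b+2\kappa+2-md}.
\end{equation}

For a function $v$ define $X_v$, $\lambda_v$ and $\Box v$ on $\C^N\setminus\{0\}$ by
\[
\del_{\bar i}v=X_v^i+\lambda_v\overline{P_i},\qquad X_v^iP_i=0,\qquad \Box v=-\del_iX_v^i .
\]
We identify tangent $(q,0)$-vectors on $Z_t$ with $(0,q)$-forms through $\del_i\leftrightarrow d\bar z_i$, with $|d\bar z_i|=1$, and we take adjoints with respect to $\mu$. Then $X_v=\dbar(v|_{Z_t})$. By \eqref{eq:dI}, $\Box=\dbar^*\dbar$ on each $Z_t$, and $\del_j\Phi^{ij}=(\dbar^*\Phi)^i$ whenever $\Phi$ is a skew matrix field with $\Phi^{ij}P_j\equiv0$. We write $\nabla''$ for the operator $\dbar$ of $Z_t$ applied to each Euclidean component of a tangent $(q,0)$-vector. It corresponds to the $(0,1)$-part of the covariant derivative.

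Wedge product with the holomorphic $k$-form $\operatorname{Res}(dz/(P-t))$ identifies $(0,q)$-forms in $L^2(\mu)$ with $(k,q)$-forms in $L^2(\mathcal H^{2k})$. It commutes with $\dbar$ up to sign and is an isometry up to a constant.

\begin{lemma}\label{lem:alg}
\textup{(a)} A holomorphic function on $Z_t$, $t\neq0$, or on $\bC\setminus\overline{B_R}$, which is $O(r^a)$ is the restriction of a polynomial of degree at most $a$.

\textup{(b)} Let $X$ be a holomorphic tangent vector field on $Z_1$ with $X=O(r^b)$, $b<d$. Then $X^i=W^{ij}P_j$ for a constant skew matrix $W$. The same holds on $\bC^*$ if $X$ is $(d-1)$-homogeneous and $\dbar^*X=0$.
\end{lemma}

\begin{proof}
On a smooth projective hypersurface of positive dimension, every section of $\mathcal O(m)$ is the restriction of a homogeneous polynomial. For $Z_t$, apply this to its projective closure, which is smooth and transverse to the hyperplane at infinity. For $\bC$, apply it to each Fourier mode of the function under $z\mapsto e^{\sqrt{-1}\theta}z$. This proves (a).

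In (b), $X$ extends to a polynomial field of degree at most $d-1$. On $Z_1$ we get $X^iP_i=g(P-1)$ with $\deg g\leq d-2$. By Euler's identity $g$ lies in the ideal $(P_1,\dots,P_N)$, which is generated in degree $d-1$. So $g=0$. All relations among a regular sequence are Koszul relations, and the claim follows.

On $\bC^*$ we get $X^iP_i=gP$ with $g$ homogeneous of degree $d-2$. The same argument gives $X^i=W^{ij}P_j+gz_i/d$. Then $-\dbar^*X=\del_iX^i-g=(N-2)g/d$ on $\bC^*$, so $g=0$.
\end{proof}

\subsection{Excess and Jacobi fields}

Let $\Omega=\omega^k/k!$ be the K\"ahler calibration. The \emph{excess} of a current $S$ with weight $\chi$ is
\[
\cE(S;\chi)=\int\chi\,(1-\Omega(\vec S))\,d\|S\| .
\]
Suppose $S=\{F=0\}$, where $\xi=(\del_iF)$ and $\xi'=(\del_{\bar i}F)$ satisfy $|\xi'|<|\xi|$ on $S$. The Jacobian $J$ of $F$ is given by $J^2=(|\xi|^2+|\xi'|^2)^2-4|\xi_i\xi'_i|^2$, and $\Omega(\vec S)=(|\xi|^2-|\xi'|^2)/J$. Hence
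\begin{equation}\label{eq:density}
1-\Omega(\vec S)=\frac{4\big(|\xi|^2|\xi'|^2-|\xi_i\xi'_i|^2\big)}{J\,(J+|\xi|^2-|\xi'|^2)} .
\end{equation}
This is a Hermitian form in $\xi'$ whose coefficients depend smoothly on $(\xi,\xi')$. We use two consequences. First, if $G\to P$ and $v'\to v$ smoothly, $G$ is holomorphic, and $\eps\to0$, then
\begin{equation}\label{eq:quad}
\eps^{-2}\,\cE(\{G+\eps v'=t\};\chi)\longrightarrow2I[\chi|X_v|^2](t).
\end{equation}
The convergence is smooth in $t$, for $t\neq0$ or, if $0\notin\spt\chi$, for all $t$.

Second, there is $\eps_0>0$ with the following property. Let $\zeta=\zeta_{M,M'}$, $\tilde\zeta=\zeta(2^l\cdot)$ and $\tilde F=2^{-ld}F(2^l\cdot)$, and assume $\|\tilde F-P\|_{C^5(A)}\leq\eps_0$. Then $f_l(t)=\cE(\{F=t\zeta\};\chi_l)$ satisfies
\begin{equation}\label{eq:dyadic}
|\nabla^m f_l(t)|\leq c\,2^{l(2k-md)}\big(\|\dbar\tilde F\|_{C^4(A)}+\|\nabla\tilde\zeta\|_{C^4(A)}\big)^2
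\end{equation}
for $|t|\leq\eps_02^{ld}$ and $m\leq3$. This follows from \eqref{eq:density} and the implicit function theorem after rescaling to $A$.

A normal field $V$ on $Z_t$ corresponds to the function $v=-dP(V)$, and $|V|^2d\mathcal H^{2k}=|v|^2d\mu$. Since $\Omega$ is closed, \eqref{eq:quad} shows that the Jacobi operator $\cL$ corresponds to $-4\Box$. On $\bC^*$, if $v$ is $a$-homogeneous then $V$ is $(a-d+1)$-homogeneous.

Let $\sfm=z_i\del_i-\bar z_i\del_{\bar i}$, the self-adjoint generator of the circle action. On $\bC^*$ we have $|X_v|^2=|(r\del_r-\sfm)v|^2/4r^2+|\dbar_bv|^2$, where $\dbar_bv$ is the part of $X_v$ orthogonal to $z$. Therefore
\begin{equation}\label{eq:sep}
4r^2\Box=-(r\del_r+\kappa)^2+\cB,\qquad \int_\Sigma\cB\phi\,\bar\phi=\int_\Sigma|(\sfm+\kappa)\phi|^2+4|\dbar_b\phi|^2 .
\end{equation}
The operator $\cB$ is elliptic, self-adjoint and non-negative, and it commutes with $\sfm$. The \emph{indicial roots} are the numbers $-\kappa\pm\sqrt\beta$, for $\beta$ an eigenvalue of $\cB$. By Lemma \ref{lem:alg}, $\ker\cB$ consists of the homogeneous polynomials of degree $-\kappa$. In particular $\cB>0$ exactly when $d<k$.

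We write $\cT$ for the space of functions $Q+P_iW^{ij}\bar z_j$, where $Q$ is a holomorphic polynomial of degree at most $d$ and $W$ is a constant skew matrix. On $\bC$ these are the Jacobi fields given by changes of polynomial and by rotations.

\subsection{Behavior at infinity}

We use two known results.

\begin{theorem}[Uniqueness of the tangent cone, \cite{Si83,Si85}]\label{thm:simon}
Outside a ball, an entire minimizer asymptotic to $\bC$ is the multiplicity-one normal graph over $\bC$ of a field $u$ with $r^{m-1}|\nabla^mu|\to0$ as $r\to\infty$, for every $m\geq0$.
\end{theorem}

\begin{theorem}[Calibration at infinity, \cite{EFM2}]\label{thm:efm}
Let $T,T'$ be entire area-minimizing integral $n$-cycles, $n\geq2$, with finite density at infinity. Suppose $T'$ is calibrated by $\Omega$, and outside a ball is smooth, of multiplicity one, and has curvature $O(r^{-1})$. If outside a ball $T$ is the normal graph over $T'$ of a $C^2$ field which is $O(r^{-(n-2)/2-\sigma})$, $\sigma>0$, then $T$ is calibrated by $\Omega$.
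\end{theorem}

\begin{cor}\label{cor:fast}
Let $T$ be an entire minimizer asymptotic to $\bC$, and let $\deg Q<d$. If $P+Q=O(r^{-b})$ on $\spt T$ for some $b>\max\{\kappa,0\}$, then $T=\llbracket\{P+Q=0\}\rrbracket$.
\end{cor}

\begin{proof}
Near infinity $T$ is a graph over $\{P+Q=0\}$ of size $O(r^{1-d-b})$, and $1-d-b<1-k$. So $T$ is calibrated by $\Omega$, and it is a holomorphic chain by King's theorem \cite{Ki}. By the maximum principle $P+Q$ vanishes on $\spt T$. Finally, $P+Q$ is irreducible and $T$ has multiplicity one near infinity.
\end{proof}

\section{A Laplacian formula for the excess}\label{sec:lap}

For a function $v$ put
\[
W_v^{ij}=|\del P|^{-2}\big(X_v^i\overline{P_j}-X_v^j\overline{P_i}\big),\qquad Y_v^i=\del_jW_v^{ij}.
\]
Then $W_v^{ij}P_j=X_v^i$ and $Y_v^iP_i=\Box v$.

\begin{lemma}\label{lem:identity}
Let $v=O_\infty(r^a)$ and $\Phi=O_\infty(r^{a-d})$ be smooth on $\C^N\setminus\{0\}$, with $\Phi$ skew and $\Phi^{ij}P_j\equiv0$. Suppose that $\Box v=0$, $\lambda_v=0$ and $\dbar\Phi=0$ on $Z_{t_0}\setminus\{0\}$. Fix $\rho>0$ and let $\chi=\psi_R-\psi_\rho$. Then for large $R$,
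\begin{align*}
\del_t\del_{\bar t}I[\chi|X_v|^2](t_0)\leq{}&\int_{Z_{t_0}}\chi\Big(|Y_v+\dbar^*\Phi|^2-\frac{|\nabla''X_v|^2}{|\del P|^2}\Big)d\mu\\
&+cR^{2(a-d+\kappa)}+c_\rho ,
\end{align*}
where $c_\rho$ is independent of $R$, and is zero if $Z_{t_0}$ misses $\overline{B_{2\rho}}$.
\end{lemma}

\begin{proof}
Write $X=X_v$, $\lambda=\lambda_v$, $W=W_v+\Phi$, $Y^i=\del_jW^{ij}$ and $E=I[\chi|X|^2]$. We compute $E_{t\bar t}(t_0)$ in two ways from \eqref{eq:dI}. We write $\simeq$ for equality up to terms containing a derivative of $\chi$. By \eqref{eq:scale} these are bounded by $cR^{2(a-d+\kappa)}+c_\rho$.

First, $|X|^2=W^{ij}P_j\,\del_i\bar v$ and $\del_i\bar v=\overline{W^{il}}\,\overline{P_l}+\bar\lambda P_i$. Since $W$ is skew,
\[
E_t\simeq I[\chi Y^i\del_i\bar v]=I\big[\chi Y^i\overline{W^{il}}\,\overline{P_l}\big]+I[\chi\bar\lambda\,\Box v].
\]
The last integrand vanishes to second order on $Z_{t_0}$. So at $t_0$,
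\begin{equation}\label{eq:first}
E_{t\bar t}\simeq I\big[\chi\big(\del_{\bar l}Y^i\,\overline{W^{il}}+|Y|^2\big)\big].
\end{equation}
Second, $|X|^2=W^{ij}\overline{W^{il}}P_j\overline{P_l}$. With $U_{lij}=\del_{\bar l}W^{ij}$ this gives
\begin{equation}\label{eq:second}
\begin{aligned}
E_{t\bar t}&\simeq I\big[\chi\,\del_j\del_{\bar l}(W^{ij}\overline{W^{il}})\big]\\
&=I\big[\chi\big(2\re(\del_{\bar l}Y^i\,\overline{W^{il}})+|Y|^2+U_{lij}\overline{U_{jil}}\big)\big].
\end{aligned}
\end{equation}
Subtracting \eqref{eq:second} from twice the real part of \eqref{eq:first}, we get at $t_0$
\[
E_{t\bar t}\simeq I\big[\chi\big(|Y|^2-U_{lij}\overline{U_{jil}}\big)\big].
\]

It remains to show that $U_{lij}\overline{U_{jil}}\geq|\nabla''X|^2/|\del P|^2$ on $Z_{t_0}$. At a given point choose unitary coordinates with $P_1=\dots=P_k=0$. There $\del_{\bar l}X^N=0$, and for $i,l\leq k$
\[
P_NU_{liN}=\del_{\bar l}X^i=\del_{\bar l}\del_{\bar i}v-\lambda\,\overline{\del_lP_i}
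\]
is symmetric in $i,l$. We split the sum into four parts.
\begin{itemize}
\item The terms with $i=N$ give $\sum_{l,j\leq k}|U_{ljN}|^2=|\nabla''X|^2/|\del P|^2$.
\item The terms with $i\leq k$ and exactly one of $j,l$ equal to $N$ pair a symmetric matrix with a skew one. They sum to zero.
\item The terms with $i\leq k$ and $j=l=N$ are non-negative.
\item For $i,j,l\leq k$ we have $U_{lij}+U_{ijl}+U_{jli}=0$. Indeed, $W_v^{ij}d\bar z_i\wedge d\bar z_j$ pulls back to zero on $Z_{t_0}$, and $\dbar\Phi=0$. Pairing this identity with $U_{lij}$ shows that these terms sum to $\frac12\sum|U_{lij}|^2\geq0$.\qedhere
\end{itemize}
\end{proof}

We are free to change $v$ away from $Z_{t_0}$. For a function $\phi$, let
\begin{equation}\label{eq:modify}
v^\circ=v-\overline{(P-t_0)}\,\lambda_v,\qquad v'=v^\circ+(P-t_0)\phi .
\end{equation}
Then $v'=v$ and $\lambda_{v'}=0$ on $Z_{t_0}$. Moreover $W_{v'}=W_{v^\circ}+(P-t_0)W_\phi$, so
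\begin{equation}\label{eq:Y}
Y_{v'}=Y_{v^\circ}+\dbar\phi\quad\text{on }Z_{t_0}.
\end{equation}
This freedom removes the positive term in Lemma \ref{lem:identity}.

\begin{theorem}\label{thm:lap}
Let $t_0\neq0$ and $a<d-\kappa$. Let $v=O_\infty(r^a)$ satisfy $\Box v=0$ on $Z_{t_0}$. For every $\eps>0$ there is $\phi\in C_c^\infty(\C^N)$ such that the function $v'$ in \eqref{eq:modify} satisfies
\[
\lim_{R\to\infty}\del_t\del_{\bar t}I[\psi_R|X_{v'}|^2](t_0)\leq\eps-\int_{Z_{t_0}}\frac{|\nabla''X_v|^2}{|\del P|^2}\,d\mu .
\]
\end{theorem}

\begin{proof}
The limit exists by \eqref{eq:scale}. The field $Y_{v^\circ}$ is tangent to $Z_{t_0}$ and is $O(r^{a-d-1})$, so it is a $(0,1)$-form in $L^2(\mu)$.

If the K\"ahler form of a complete K\"ahler manifold is the differential of a $1$-form of at most linear growth, then there are no non-zero $L^2$ harmonic forms outside the middle degree \cite{CX,JZ}. This applies to $(k,1)$-forms on $Z_{t_0}$. Hence the forms $(\dbar\dbar^*+\dbar^*\dbar)\theta$, with $\theta$ a smooth compactly supported $(0,1)$-form, are dense in $L^2(\mu)$. Choose $\theta$ with
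\[
\|Y_{v^\circ}+\dbar\dbar^*\theta+\dbar^*\dbar\theta\|^2_{L^2(\mu)}<\eps .
\]
Extend $\phi=\dbar^*\theta$ and $\Phi=\dbar\theta$ to $\C^N$ with compact support, keeping $\Phi^{ij}P_j\equiv0$. Now apply Lemma \ref{lem:identity} to $v'$ and $\Phi$ with $\rho$ small, and use \eqref{eq:Y}.
\end{proof}

\section{Refined asymptotics for Jacobi fields}\label{sec:lin}

In this section and the next, $d\geq k$ and $a$ is a number with
\begin{equation}\label{eq:a}
d-1<a<d+1,\qquad a<d-\kappa .
\end{equation}
Fix $\sigma\in(0,1/2)$ so that $a-d<-\kappa-2\sigma$ and $\cB$ has no eigenvalue in $(0,4\sigma^2]$.

Let $v=O_\infty(r^a)$ be smooth on $\C^N$ and zero near the origin, with $\Box v=0$ on $\bC\setminus B_3$. Let $\ell_R$ be the first-order Taylor polynomial of $I[\psi_R|X_v|^2]$ at $t=0$. For $t\neq0$ and $w\in C_c^\infty(\C^N)$ define
\begin{equation}\label{eq:e}
e(t,w)=\lim_{R\to\infty}\big(I[\psi_R|X_{v+w}|^2](t)-\ell_R(t)\big),\qquad e(t)=\inf_we(t,w).
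\end{equation}
By \eqref{eq:scale}, $|\nabla_t^2I[\chi_l|X_v|^2]|\leq c\,2^{2l(a-d+\kappa)}$. So the limit exists locally uniformly, and $e:\C\setminus\{0\}\to[-\infty,\infty)$ is upper semicontinuous.

\begin{theorem}\label{thm:linear}
Suppose the means of $e$ over the circles $|t|=s$ are bounded below, uniformly in $s>0$. Then there is $\tau\in\cT$, of degree at most $a$, such that $v=\tau+O(r^{-\kappa-\sigma})$ on $\bC$.
\end{theorem}

We first solve the Jacobi equation on $Z_t$. We write $C^{m,1/2}_b$ for the weighted H\"older space of functions of growth $r^b$.

\begin{lemma}\label{lem:fredholm}
Let $t\neq0$ and $b=-\kappa-\sigma$. The image of $\Box:C^{2,1/2}_b(Z_t)\to C^{0,1/2}_{b-2}(Z_t)$ consists of those $f$ with $\int f\overline Q\,d\mu=0$ for all polynomials $Q$ of degree at most $-\kappa$. On this image $\Box$ has a bounded right inverse.
\end{lemma}

\begin{proof}
The manifold $Z_t$ is asymptotically conical, and its operator $\Box$ differs from \eqref{eq:sep} by terms of relative size $O(r^{-d})$. As $b$ is not an indicial root, $\Box$ is Fredholm, and its image is the annihilator of the solutions of $\Box h=0$ with $h=O(r^{-\kappa+\sigma})$ \cite{LM,Ma}. By the same theory and our description of $\ker\cB$, such a solution has the form
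\[
h=Q_1\log r+Q_2+O_\infty(r^{-\kappa-\sigma}),
\]
with $Q_1,Q_2$ homogeneous polynomials of degree $-\kappa$. Then
\[
0=\int\Box h\;\psi_R\overline{Q_1}\,d\mu=\int\overline{Q_1}\,X_h^i\del_i\psi_R\,d\mu\longrightarrow-\frac14\int_\Sigma|Q_1|^2,
\]
so $Q_1=0$. Testing the equation with $\psi_R(h-Q_2)$ now gives $X_h=0$. By Lemma \ref{lem:alg}, $h$ is a polynomial of degree at most $-\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
The function $\Box v=O_\infty(r^{a-2})$ vanishes on $\bC\setminus B_3$, and $Z_t$ lies within $O(r^{1-d})$ of $\bC$. So the restriction of $\Box v$ to $Z_t$ is $O_\infty(r^{a-d-2})$. We have
\begin{equation}\label{eq:ew}
e(t,w)=e(t,0)+\int_{Z_t}\big(2\re(\bar w\,\Box v)+|X_w|^2\big)d\mu .
\end{equation}
Use this formula to define $e(t,w)$ whenever the restriction of $w$ to $Z_t$ is $O_\infty(r^{-\kappa-\sigma})$. Cutting off shows that this does not change the infimum.

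\emph{Minimizers exist.} Suppose $\int_{Z_t}\overline Q\,\Box v\,d\mu\neq0$ for some $t\neq0$ and some polynomial $Q$ of degree at most $-\kappa$. The same then holds for all nearby $t$. The function $w=\zeta_{M,M}Q$ has $\int|X_w|^2d\mu\leq c/M$. Inserting large multiples of $w$ in \eqref{eq:ew} gives $e=-\infty$ on an open set, contrary to the hypothesis.

So by Lemma \ref{lem:fredholm} and elliptic estimates there is $w_t=O_\infty(r^{-\kappa-\sigma})$ on $Z_t$ with $\Box(v+w_t)=0$. Completing the square in \eqref{eq:ew} gives
\[
e(t)=e(t,w_t)=e(t,0)-\int_{Z_t}|X_{w_t}|^2d\mu .
\]
The dilation $z\mapsto t^{1/d}z$ turns the equation for $w_t$ into an equation on $Z_1$. Its right side is continuous in $t$ with values in $C^{0,1/2}_{-\kappa-\sigma-2}$, because $a-d<-\kappa-\sigma$. Hence $e$ is continuous.

\emph{The function $e$ is harmonic.} Fix $t_0\neq0$ and $\eps>0$. Extend $w_{t_0}$ to a function on $\C^N$ which is $O_\infty(r^{-\kappa-\sigma})$. Apply Theorem \ref{thm:lap} to $v+w_{t_0}$, and write the resulting function as $v+w$. Then $w=O_\infty(r^a)$, and its restriction to each $Z_t$, $t\neq0$, is $O_\infty(r^{-\kappa-\sigma})$. So $g(t)=e(t,w)$ satisfies $g\geq e$ and $g(t_0)=e(t_0)$. Integration by parts shows that
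\[
g=\lim_{R\to\infty}\Big(I[\psi_R|X_{v+w}|^2]-\ell_R+2\re I[\bar wX_v^i\del_i\psi_R]\Big).
\]
By \eqref{eq:scale}, the second derivatives of the first term converge locally uniformly, and those of the last term tend to zero. Thus $g$ is $C^2$, and
\begin{equation}\label{eq:barrier}
g_{t\bar t}(t_0)\leq\eps-\int_{Z_{t_0}}\frac{|\nabla''X_{v+w_{t_0}}|^2}{|\del P|^2}\,d\mu .
\end{equation}

So $e$ is a continuous function which is superharmonic in the barrier sense, and therefore superharmonic. Its mean over $|t|=s$ is a concave function of $\log s\in\R$. Being bounded below, this mean is constant, and so $e$ is harmonic. Since $g-e$ has a minimum at $t_0$, we get $g_{t\bar t}(t_0)\geq0$. As $\eps$ is arbitrary, the integral in \eqref{eq:barrier} vanishes.

\emph{Conclusion.} The field $X_{v+w_1}$ is holomorphic on $Z_1$ and is $O(r^{a-1})$. By Lemma \ref{lem:alg} it equals $W^{ij}P_j$ with $W$ constant and skew, and $W=0$ if $a<d$. Then $v+w_1-\bar z_iW^{ij}P_j$ is holomorphic on $Z_1$. Hence $v+w_1=\tau$ on $Z_1$ for some $\tau\in\cT$ of degree at most $a$. The function $v-\tau$ is $O_\infty(r^a)$ on $\C^N$ and $O(r^{-\kappa-\sigma})$ on $Z_1$. On $\bC$ it is therefore $O(r^{-\kappa-\sigma})+O(r^{a-d})$.
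\end{proof}

\section{Cones of degree $d>k$}\label{sec:high}

Let $T$ be an entire minimizer asymptotic to $\bC$, and let $T_j=(2^{-j})_\#T$. We allow $d=k$ until the last proof of this section.

\subsection{Algebraic models}

Let $\cP$ be the space of pairs $p=(Q,W)$. Here $W$ is a constant skew matrix, and $Q$ is a polynomial of degree at most $d$ whose degree-$d$ part $Q_d$ lies in a fixed complement of $\C P$. Let $g_p\in SO(2N)$ be the exponential of the map $z\mapsto W\bar z$, and put
\[
G_p=(P+Q)\circ g_p,\qquad \tau_p=Q+P_iW^{ij}\bar z_j,\qquad p^{\rm top}=(Q_d,W).
\]
The set $\{G_p=0\}$ is calibrated by $g_p^*\Omega$, and $\tau_p$ is the derivative of $G$ at $0$ in the direction $p$. Every element of $\cT$ agrees on $\bC$ with some $\tau_p$. If $\tau_p$ vanishes on an open subset of $\bC^*$, then so does $X^j_{\tau_p}=P_iW^{ij}$, and it follows that $p=0$. Hence for small $p,p'$ and large $j$,
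\begin{equation}\label{eq:inj}
|p-p'|\leq c\sup_{\spt T_j\cap\{1\leq r\leq2\}}|G_p-G_{p'}| .
\end{equation}

Let $\Lambda:\cP\to\cP$ fix $W$ and multiply the degree-$m$ part of $Q$ by $2^{m-d}$. Then $G_{\Lambda p}(z)=2^{-d}G_p(2z)$. For large $j$ let
\[
\delta_j=\min_p\ \sup_{\spt T_j\cap A}|G_p|,
\]
where $p$ ranges over a small closed ball, and let $p_j$ attain the minimum. By Theorem \ref{thm:simon} and \eqref{eq:inj},
\begin{equation}\label{eq:step}
\delta_j\to0,\qquad p_j\to0,\qquad|p_{j+1}-\Lambda p_j|\leq c(\delta_j+\delta_{j+1}).
\end{equation}

\subsection{Blow-downs}

Given a function $f$ on a small normal graph over $\bC$, let $\Ext f$ be its extension which is constant along the normal fibers, multiplied by a fixed $0$-homogeneous cutoff equal to $1$ near $\bC^*$.

Suppose $j_i\to\infty$, $q_i\to0$ in $\cP$, and $\eps_i>0$ tends to $0$. Suppose also that, with $a$ as in \eqref{eq:a},
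\begin{equation}\label{eq:growth}
|G_{q_i}|\leq c\,\eps_i\,r^a\quad\text{on }\spt T_{j_i}\setminus B_1 .
\end{equation}
Put
\[
v_i=-\eps_i^{-1}(1-\psi_{3/2})\Ext\big(G_{q_i}|_{\spt T_{j_i}}\big),\qquad F_i=G_{q_i}+\eps_iv_i .
\]
By Theorem \ref{thm:simon}, $r^{m-d}|\nabla^m(F_i-P)|\to0$ uniformly on $r\geq1$ for each $m$. Thus $T_{j_i}=\llbracket\{F_i=0\}\rrbracket$ outside $B_3$.

Both $T_{j_i}$ and $\{G_{q_i}=0\}$ are minimal graphs over $\bC\setminus B_1$. The difference of their graph functions solves a linear elliptic system which converges to the Jacobi equation. So the $v_i$ are uniformly $O_\infty(r^a)$, and a subsequence converges locally smoothly to a function $v$ as in Section \ref{sec:lin}. We call $v$ a \emph{blow-down}.

Fix a radial function $\eta\in C_c^\infty(B_4)$ with $0\leq\eta\leq1$ and $\eta=1$ on $B_3$.

\begin{lemma}[Comparison]\label{lem:compare}
If $v$ is a blow-down, then for every $s>0$
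\[
\mean_{|t|=s}e(t)\geq-\int_{\bC}\eta|X_v|^2d\mu .
\]
\end{lemma}

\begin{proof}
Fix $w_1,\dots,w_n\in C_c^\infty(\C^N)$. Take $R=2^{l_0}\geq4$ so large that their supports lie in $B_R$ and $s\leq\eps_0R^d$. For $|t|=s$ and $M>l_0$ let
\[
S_{t,m}=\llbracket\{F_i+\eps_iw_m=t\,\zeta_{M,M}\}\rrbracket .
\]
Since $t$ is a regular value of $P$, this is a smooth oriented submanifold for large $i$. It agrees with $T_{j_i}$ outside a compact set.

We measure excess with the calibration $g_{q_i}^*\Omega$, whose integral over the cycle $S_{t,m}-T_{j_i}$ is zero. By minimality, $S_{t,m}$ has at least as much excess as $T_{j_i}$ in a large ball. Dropping the term $\cE(T_{j_i};\eta)\geq0$, we get
\[
0\leq\min_m\cE(S_{t,m};\psi_R)-\cE(T_{j_i};\psi_R-\eta)+\sum_{l\geq l_0}\big(f_l(t)-f_l(0)\big),
\]
where $f_l(t)=\cE(\{F_i=t\zeta_{M,M}\};\chi_l)$.

Average over $|t|=s$. The terms linear in $t$ disappear, so by \eqref{eq:dyadic} the mean of the sum is at most
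\[
cs^2\sum_{l\geq l_0}2^{2\kappa l}\eps_i^22^{2(a-d)l}+cs^2\sum_{l=M-2}^{2M}\frac{2^{2\kappa l}}{M^2}
\leq cs^2\big(\eps_i^2R^{2(a-d+\kappa)}+M^{-1}\big).
\]
Here we used $\kappa\leq0$. Let $M\to\infty$, divide by $2\eps_i^2$, and let $i\to\infty$. By \eqref{eq:quad}, and since $\ell_R$ has mean $I[\psi_R|X_v|^2](0)$,
\[
\mean_{|t|=s}\ \min_m\big(I[\psi_R|X_{v+w_m}|^2]-\ell_R\big)\geq-\int_\bC\eta|X_v|^2d\mu-cs^2R^{2(a-d+\kappa)} .
\]
Letting $R\to\infty$ proves the bound with $\min_me(t,w_m)$ in place of $e(t)$. The infimum defining $e$ may be taken over a countable set of $w$, so monotone convergence completes the proof.
\end{proof}

\begin{lemma}\label{lem:trivial}
Every blow-down agrees on $\bC\setminus B_4$ with $\tau_p$ for some $p\in\cP$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:compare} and Theorem \ref{thm:linear}, $v=\tau_p+O(r^{-\kappa-\sigma})$ on $\bC$, with $\tau_p$ of degree at most $a$. Replace $q_i$ by $q_i+\eps_ip$. This preserves \eqref{eq:growth}, and changes the blow-down to $v-\tau_p$ on $\bC\setminus B_3$. By elliptic estimates and the form of $\Ext$, we may therefore assume that $v=O_\infty(r^{-\kappa-\sigma})$ on $\C^N$.

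Take $w=-\psi_\rho v$ in \eqref{eq:e} and let $\rho\to\infty$. This gives $\mean_{|t|=1}e\leq-\int_\bC|X_v|^2d\mu$. By Lemma \ref{lem:compare}, $\int_\bC(1-\eta)|X_v|^2d\mu\leq0$. So $v$ is holomorphic on $\bC\setminus\overline{B_4}$, and there it is a polynomial of degree less than $d$ by Lemma \ref{lem:alg}.
\end{proof}

\begin{theorem}\label{thm:rate}
Suppose $d\geq k$, and $2^{\alpha j}\delta_j\to0$ for some non-zero $\alpha\in(-1,1)$ with $\alpha>\kappa$. Then $T=\llbracket\{P+Q=0\}\rrbracket$ with $\deg Q<d$.
\end{theorem}

\begin{proof}
The number $a=d-\alpha$ satisfies \eqref{eq:a}. Let $\eps_j=\sup_{l\geq0}2^{\alpha l}\delta_{j+l}$, so that $\eps_j\to0$. Put $q_j=p_j$ if $\alpha<0$, and $q_j=p_j-p_j^{\rm top}$ if $\alpha>0$. Summing \eqref{eq:step} gives
\[
|p_{j+l}-\Lambda^lq_j|\leq c\,2^{-\alpha l}\eps_j\qquad(l\geq0).
\]
When $\alpha>0$, we sum the top parts from $j+l$ to infinity, and use that $\Lambda$ contracts the other parts by a factor of at least $2$. It follows that $|G_{q_j}|\leq c\eps_jr^a$ on $\spt T_j\setminus B_1$.

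We claim that $\delta_j$ decays faster than any exponential. This is clear if some $\eps_j$ is zero. Otherwise every sequence of indices has a subsequence which defines a blow-down, and Lemma \ref{lem:trivial} gives a corresponding $p$. Using the parameter $\Lambda^2(q_j+\eps_jp)$ in the definition of $\delta_{j+2}$ shows that $\delta_{j+2}=o(\eps_j)$. Since $2^{\alpha l}\eps_{j+l}\leq\eps_j$, we get $\eps_{j+2}=o(\eps_j)$, which proves the claim.

By \eqref{eq:step}, $\Lambda^{-j}p_j$ converges faster than any exponential to some $p$, and $p^{\rm top}=\lim p_j^{\rm top}=0$. So $G_p=P+Q$ with $\deg Q<d$, and $G_p$ decays on $\spt T$ faster than any power of $r$. Now apply Corollary \ref{cor:fast}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} when $d>k$]
Apply Theorem \ref{thm:rate} with $\alpha=-1/2$.
\end{proof}

\section{Cones of degree $d=k$}\label{sec:border}

Now $\kappa=0$, and Theorem \ref{thm:rate} requires exponential decay of $\delta_j$. In general, non-integrable Jacobi fields can cause logarithmic convergence to a cone \cite{AS}. We exclude this using the competitors of Lemma \ref{lem:compare}.

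Let $\cJ$ be the finite-dimensional space of $d$-homogeneous solutions of $\Box h=0$ on $\bC^*$. Let $\cJ'$ be a complement in $\cJ$ of the solutions which are restrictions of elements of $\cT$. The following homogeneous version of Theorem \ref{thm:lap} is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:cone}
If $d=k$, each $h\in\cJ'$ has a smooth $d$-homogeneous extension $\tilde h$ to $\C^N\setminus\{0\}$, linear in $h$, such that for some $c_1>0$ independent of $h$,
\[
\del_t\del_{\bar t}I[\chi_0|X_{\tilde h}|^2](0)\leq-c_1|h|^2 .
\]
\end{lemma}

Choose $\alpha\in(0,1)$ so that $d$ is the only indicial root in $[d-\alpha,d+\alpha]$. In this section we put
\[
\eps_j=\max_i2^{-\alpha|i-j|}\delta_i .
\]
We may assume $\eps_j>0$. Note that $\eps_j\to0$ and $\eps_{j+l}\leq2^{\alpha|l|}\eps_j$. For $q=(Q,W)\in\cP$ and $h\in\cJ'$ let $H_{q,h}=(P+Q+\tilde h)\circ g_q$.

\begin{lemma}\label{lem:defining}
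There are $q_j\to0$ in $\cP$, $h_j\in\cJ'$, and a smooth function $F$ with $T=\llbracket\{F=0\}\rrbracket$ outside a ball, such that as $j\to\infty$
\begin{gather*}
\|2^{-jd}F(2^j\cdot)-H_{q_j,h_j}\|_{C^5(A)}+|q_{j+1}-\Lambda q_j|=o(\eps_j),\\
|h_j|\leq c\eps_j,\qquad\delta_j\leq c|h_j|+o(\eps_j).
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{eq:step} and elliptic estimates, any sequence of indices has a subsequence along which the following hold. The functions $-G_{p_j}/\eps_j$ on $\spt T_j$ converge locally smoothly to a solution of $\Box v=0$ on $\bC^*$. For each integer $l$, $(\Lambda^{-l}p_{j+l}-p_j)/\eps_j$ converges to some $\pi_l\in\cP$. Moreover
\[
|v-\tau_{\pi_l}|\leq2^{ld+\alpha|l|}\ \text{ on }\bC\cap2^lA,\qquad|\Lambda^l(\pi_{l+1}-\pi_l)|\leq c\,2^{\alpha|l|}.
\]
Since $\alpha<1$, $\pi_l-\pi_l^{\rm top}$ converges to some $\pi$ as $l\to-\infty$, and $|\Lambda^l(\pi_l-\pi)|\leq c\,2^{\alpha|l|}$ for all $l$. Thus $|v-\tau_\pi|\leq c(r^{d+\alpha}+r^{d-\alpha})$ on $\bC^*$. By \eqref{eq:sep} and the choice of $\alpha$, $v-\tau_\pi\in\cJ$. So $v=\tau_p+h$ with $p\in\cP$ and $h\in\cJ'$. Hence the restriction of $H_{p_j+\eps_jp,\,\eps_jh}$ to $\spt T_j$ is $o(\eps_j)$, with all derivatives, on each fixed annulus.

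Since the original sequence was arbitrary, we can choose $q_j,h_j$ for all large $j$ so that $|q_j-p_j|+|h_j|\to0$ and $H_{q_j,h_j}$ is $o(\eps_j)$ in $C^5$ on $\spt T_j\cap\{1/4\leq r\leq16\}$. The map $(p,h)\mapsto\tau_p+h$ is injective, so \eqref{eq:inj} also holds for the family $H_{q,h}$. This gives $|h_j|\leq c\eps_j$ and
\[
|q_{j+1}-\Lambda q_j|+|h_{j+1}-h_j|=o(\eps_j).
\]
Using $q_j$ in the definition of $\delta_j$ gives the bound on $\delta_j$. Finally, put
\[
F^0(z)=\sum_j\chi_j(z)\,2^{jd}H_{q_j,h_j}(2^{-j}z),\qquad F=F^0-\Ext(F^0|_{\spt T}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} when $d=k$]
Fix $l_0\geq1$ with $\eps_02^{l_0d}\geq1$, where $\eps_0$ is the constant of \eqref{eq:dyadic}. Let $j$ be large, $M\geq l_0+2$, $\zeta=\zeta_{M,M'}$, and
\[
\hat F=\psi_1G_{q_j}+(1-\psi_1)2^{-jd}F(2^j\cdot),\qquad S_t=\llbracket\{\hat F=t\zeta\}\rrbracket .
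\]
For $|t|=1$, $S_t$ is smooth and agrees with $T_j$ outside a compact set. Below, constants are independent of $j,M,M'$, and $o(1)$ refers to $j\to\infty$.

The best complex structure may drift with the scale, so on $2^lA$ we use the calibration $\Omega_l=g_{q_{j+l}}^*\Omega$. Let $f_l(t)$ be the excess of $S_t$ with weight $\chi_l$, relative to $\Omega_l$. Let
\[
b_l(t)=(S_t-T_j)\big((1-\psi_{2^{l+1}})(\Omega_{l+1}-\Omega_l)\big).
\]
Summation by parts gives
\[
(S_t-T_j)\Big(\psi_{2^{l_0}}\Omega_{l_0}+\sum_{l\geq l_0}\chi_l\Omega_l\Big)=\sum_{l\geq l_0}b_l(t).
\]
By \eqref{eq:density}, the excess of $S_t$ with weight $\psi_{2^{l_0}}$, relative to $\Omega_{l_0}$, is at most $c\eps_j^2$. So minimality of $T_j$ gives, for $|t|=1$,
\begin{equation}\label{eq:border}
0\leq c\eps_j^2+\sum_{l\geq l_0}\big(f_l(t)-f_l(0)+b_l(t)\big).
\end{equation}

We estimate the mean of each term, starting with $b_l$. Let $K_t$ be the chain swept out by $S_{st}$, $0\leq s\leq1$, outside $B_{2^{l_0}}$. By Stokes' theorem,
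\[
b_l(t)=-K_t\big(d\psi_{2^{l+1}}\wedge\Xi\big),\qquad\Xi=\Omega_{l+1}-\Omega_l .
\]
This expression is defined for $|t|\leq1$, vanishes at $t=0$, is linear in $\Xi$, and depends on $\hat F$ and $\zeta$ only in $2^lA$. Since $d=k$, its second $t$-derivatives are invariant under rescaling to $A$. They are Lipschitz functions of the rescaled pair $(\hat F,\zeta)\in C^5(A)$.

Suppose we replace the rescaled $\hat F$ by $G=G_{q_{j+l}}$, replace $\zeta$ by one of its values on $2^lA$, and remove the $(k,k)$-part of $\Xi$ for the complex structure of $G$. The expression then vanishes identically. Indeed, by Stokes' theorem it is a difference of integrals of $\psi_2\Xi$ over two level sets of $G$, and these are complex hypersurfaces. Now $|\Xi|=o(\eps_{j+l})$. The $(k,k)$-part of $\Xi$ is $o(\eps_{j+l}^2)$, because a rotation changes $\omega$ to first order by a form of type $(2,0)+(0,2)$. Therefore
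\[
\Big|\mean_{|t|=1}b_l\Big|\leq o(1)\,\eps_{j+l}\big(\eps_{j+l}+\|\nabla\tilde\zeta\|_{C^4(A)}\big),\qquad\tilde\zeta=\zeta(2^l\cdot).
\]

For $l\leq M-2$ we have $\zeta=1$ on $2^lA$. By \eqref{eq:quad}, \eqref{eq:dyadic} and Lemmas \ref{lem:cone} and \ref{lem:defining},
\begin{align*}
\mean_{|t|=1}\big(f_l(t)-f_l(0)\big)&\leq\del_t\del_{\bar t}f_l(0)+c\,2^{-ld}\eps_{j+l}^2\\
&\leq-c_2\delta_{j+l}^2+o(1)\eps_{j+l}^2+c\,2^{-l(d-2\alpha)}\eps_j^2
\end{align*}
with $c_2>0$. For $M-1\leq l\leq M+M'$ this mean is at most $c(\eps_{j+l}+1/M')^2$, by \eqref{eq:dyadic}. The terms of \eqref{eq:border} with larger $l$ vanish. Finally, the definition of $\eps_j$ gives
\[
\sum_{l=0}^M\eps_{j+l}^2\leq c\Big(\eps_j^2+\eps_{j+M}^2+\sum_{l=l_0}^{M-2}\delta_{j+l}^2\Big).
\]
We insert these bounds in the mean of \eqref{eq:border} and absorb the $o(1)$ terms. For all large $j$ this gives
\[
\sum_{l=0}^M\eps_{j+l}^2\leq c\eps_j^2+c\sum_{l=M}^{M+M'}\big(\eps_{j+l}+1/M'\big)^2 .
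\]

Taking $M'=1$ and $M\to\infty$ shows that $\sum_l\eps_{j+l}^2<\infty$. Taking $M'=M\to\infty$ then gives $\sum_{l\geq0}\eps_{j+l}^2\leq c\eps_j^2$ for all large $j$. So the tails of this series decay geometrically, and hence so does $\delta_j$. Theorem \ref{thm:rate} completes the proof.
\end{proof}

\section{Cones of degree $d<k$}\label{sec:low}

\begin{lemma}\label{lem:eigen}
If $2\leq d<2k-3$, there is a non-zero $a$-homogeneous solution of $\Box v=0$ on $\bC^*$ with $-\kappa<a<d$ and $\sfm v=-v$. It is not holomorphic.
\end{lemma}

\begin{proof}
The functions $\bar z_i$ satisfy $\sfm\bar z_i=-\bar z_i$. On $\Sigma$ we have $\sum|\bar z_i|^2=1$ and $\sum|\dbar_b\bar z_i|^2=k-1$. By \eqref{eq:sep}, the lowest eigenvalue $\beta$ of $\cB$ on the functions with $\sfm\phi=-\phi$ satisfies
\[
\beta\leq(\kappa-1)^2+4(k-1)=k^2-(d-1)(2k-d-3)<k^2 .
\]
No non-zero polynomial satisfies $\sfm v=-v$, so $\beta>0$. Take $v=r^{-\kappa+\sqrt\beta}\phi$ for a corresponding eigenfunction $\phi$. By Lemma \ref{lem:alg} it is not holomorphic.
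\end{proof}

For $P=z_1^2+\dots+z_4^2$ one computes $\Box\bar z_i=r^{-2}\bar z_i$ on $\bC^*$. So $\phi=\bar z_1$ is an eigenfunction with eigenvalue $8$, and the corresponding normal Jacobi field grows like $r^{2\sqrt2-2}$.

The next theorem is in the spirit of the constructions for hypersurfaces in \cite{CHS,HS,Ch}. Corollary \ref{cor:fast} takes the place of the barriers available in codimension one.

\begin{theorem}\label{thm:realize}
Let $d<k$, and let $V$ be a $\gamma$-homogeneous normal Jacobi field on $\bC^*$ with $1-k<\gamma<1$. Then there is an entire minimizer asymptotic to $\bC$ whose graph function is $V+O_\infty(r^{\gamma'})$ for some $\gamma'<\gamma$.
\end{theorem}

\begin{proof}
Write $\|\cdot\|_b$ for the $C^{2,1/2}_b$ norm of a normal field, that is, the supremum of the rescaled and weighted local norms. Write $\|\cdot\|'_b$ for the $C^{0,1/2}_b$ norm. The minimal surface system for normal graphs over $\bC$ has the form $\cL u=\mathcal Q(u)$. When $\|u\|_1$ and $\|u'\|_1$ are small,
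\begin{equation}\label{eq:Q}
\|\mathcal Q(u)-\mathcal Q(u')\|'_{b-2}\leq c\,(\|u\|_1+\|u'\|_1)\,\|u-u'\|_b .
\end{equation}

\emph{An exterior solution.} Choose $\gamma'$ with $\max\{2\gamma-1,1-k\}<\gamma'<\gamma$ so that $\gamma'+d-1$ is not an indicial root. On $\bC\setminus B_{R_0}$ the operator $\cL:C^{2,1/2}_{\gamma'}\to C^{0,1/2}_{\gamma'-2}$ has a right inverse \cite{LM,Ma}, whose norm is independent of $R_0$ by scaling. For large $R_0$, \eqref{eq:Q} and the contraction mapping theorem give a solution $u=V+O_\infty(r^{\gamma'})$ of the minimal surface system on $\bC\setminus B_{R_0}$. This step does not use $d<k$. Given a small $\eps>0$, we enlarge $R_0$ so that $\|u\|_1\leq\eps$.

\emph{Plateau problems.} Let $T_R$ minimize area among integral currents whose boundary is the graph of $u$ over $\bC\cap\del B_R$. As $R\to\infty$, the boundaries of $(1/R)_\#T_R$ converge smoothly to $\Sigma$. Any subsequential limit minimizes area with boundary $\Sigma$, so it is calibrated by $\Omega$. It is therefore a holomorphic chain away from $\Sigma$, and $P$ vanishes on it by the maximum principle. So the limit is $\bC\cap B_1$, and the masses converge. By Allard's interior and boundary regularity theorems \cite{Al72,Al75}, the convergence is smooth away from the origin, up to the boundary.

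Call $\rho\geq R_0$ \emph{good} if $T_R$ differs by a current supported in $B_{2\rho}$ from the graph of a field $u_R$ on $\bC\cap(\overline{B_R}\setminus B_\rho)$, with $\|u_R\|_1\leq\eps$ and $u_R=u$ on $\del B_R$. Let $\rho_R$ be the infimum of the good radii. We have just seen that $\rho_R/R\to0$.

\emph{A uniform estimate.} Since $d<k$, the first eigenvalue $\beta_1$ of $\cB$ is positive. Fix $0<\sigma<\sqrt{\beta_1}$ and put $b=1-k-\sigma$. Let $R\geq4\rho$, and let $w$ be a field on $\bC\cap(\overline{B_R}\setminus B_\rho)$ which vanishes on $\del B_R$. Then
\begin{equation}\label{eq:annulus}
\|w\|_b\leq c\big(\|\cL w\|'_{b-2}+\|w|_{\{r\leq2\rho\}}\|_b\big),
\end{equation}
with $c$ independent of $\rho$ and $R$. Indeed, with $s=\log r$, the operator $r^{k+1}\cL\,r^{1-k}$ corresponds to $\del_s^2-\cB$. So $y(s)=\|r^{k-1}w(r\,\cdot)\|_{L^2(\Sigma)}$ satisfies
\[
y''\geq\beta_1y-ce^{-\sigma s}\|\cL w\|'_{b-2}
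\]
weakly. Comparison with a multiple of $e^{-\sigma s}$, followed by Schauder estimates, gives \eqref{eq:annulus}.

Apply \eqref{eq:annulus} to $u_R-u$. If $\eps$ is small, \eqref{eq:Q} lets us absorb the first term on the right, and we obtain
\begin{equation}\label{eq:decay}
|u_R-u|\leq c\rho_R\,(r/\rho_R)^{1-k-\sigma}\qquad(\rho_R<r\leq R).
\end{equation}

\emph{The radii $\rho_R$ are bounded.} By monotonicity, $\|T_R\|(B_s)\leq cs^{2k}$ for $s\leq R/2$. Suppose $\rho_R\to\infty$ along a sequence. A subsequence of $(1/\rho_R)_\#T_R$ converges to an entire minimizer $T'$. By \eqref{eq:decay} and $\gamma<1$, $T'$ is a graph over $\bC$ of size $O(r^{1-k-\sigma})$ outside a ball. So $P=O(r^{-\kappa-\sigma})$ on $\spt T'$, and $T'=\bC$ by Corollary \ref{cor:fast}. By Allard's theorem the convergence is smooth on $\{1/8\leq r\leq8\}$. Thus $\rho_R/2$ is good for large $R$, a contradiction.

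So a subsequence of the $T_R$ converges to an entire minimizer. By \eqref{eq:decay} and elliptic estimates, its graph function is $u+O_\infty(r^{1-k-\sigma})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
If $2\leq d<k$, then $d<2k-3$. Take $v$ from Lemma \ref{lem:eigen}, and let $T$ be the minimizer which Theorem \ref{thm:realize} gives for the corresponding normal field.

Suppose $\spt T$ is complex for a constant orthogonal complex structure $J'$. Then $J'$ preserves the normal planes of $\bC^*$, and on each it equals the standard structure up to sign. The sign is constant since $\bC^*$ is connected. These planes span $\C^N$, so $J'$ is the standard structure up to sign. Hence $P$ is holomorphic on $\spt T$. But the functions $R^{-a}P(Rz)$ on $R^{-1}\spt T$ converge smoothly to $-v$ on $\bC^*$ as $R\to\infty$. So $v$ is holomorphic, a contradiction.
\end{proof}

\appendix

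\section{Homogeneous extensions}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:cone}]
Since $\kappa=0$, a $(-2)$-homogeneous function has the same $\mu$-integral over every dyadic annulus of $\bC^*$. So we may integrate by parts over $\Sigma$ in expressions of that homogeneity: insert the cutoff $\psi_R-\psi_1$, divide by $\log R$, and let $R\to\infty$. Homogeneity of a form refers to its Euclidean components.

Let $\cD=\dbar+\dbar^*$, acting from $0$-homogeneous $(0,q)$-forms with $q$ even to $(-1)$-homogeneous ones with $q$ odd. This is an elliptic differential operator on the odd-dimensional closed manifold $\Sigma$, so it has index zero.

The Bochner--Kodaira formula for $(k,q)$-forms on a K\"ahler manifold has no curvature term when written with $\nabla''$. It gives $\int_\Sigma|\cD\Psi|^2=\int_\Sigma|\nabla''\Psi|^2$. So if $\cD\Psi=0$, the components of $\Psi$ are holomorphic and $0$-homogeneous, hence constant. A constant $q$-vector with $q\geq1$ which is everywhere tangent to $\bC^*$ is zero, since the $P_i$ are linearly independent. Thus $\ker\cD$ consists of the constant functions, and the cokernel has dimension one.

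By \eqref{eq:sep}, the form $\dbar\log r^2$ is annihilated by $\dbar$ and $\dbar^*$. It corresponds to the field $z/r^2$. Hence a $(-1)$-homogeneous tangent field $Y$ lies in the image of $\cD$ if and only if
\begin{equation}\label{eq:flux}
\int_\Sigma Y^i\bar z_i=0 .
\end{equation}

Given $h\in\cJ'$, let $v=\Ext h-\overline P\lambda_{\Ext h}$. We check \eqref{eq:flux} for $Y_v$. Since $W_v$ is skew and $\chi_0$ is radial, $\chi_0Y_v^i\bar z_i=\del_j(\chi_0W_v^{ij}\bar z_i)$. Also $X_v^i\bar z_i=\frac12(d-\sfm)v-d\lambda_v\overline P$. So by \eqref{eq:dI},
\[
I[\chi_0Y_v^i\bar z_i](0)=\del_tI[\chi_0X_v^i\bar z_i](0)=\tfrac12\,\del_tI[\chi_0(d-\sfm)v](0).
\]
Now $I[\chi_0v(e^{\sqrt{-1}\theta}\cdot)](t)=I[\chi_0v](e^{\sqrt{-1}d\theta}t)$. Differentiating in $\theta$ and $t$ gives $\del_tI[\chi_0\sfm v](0)=d\,\del_tI[\chi_0v](0)$, which proves \eqref{eq:flux}.

We can therefore solve $\cD\Psi=-Y_v$, linearly in $h$. Let $\phi,\Phi,\Psi_4$ be the parts of $\Psi$ of degrees $0,2,4$. Then
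\[
Y_v+\dbar\phi+\dbar^*\Phi=0,\qquad\dbar\Phi+\dbar^*\Psi_4=0 .
\]
The two terms of the second equation are orthogonal, so $\dbar\Phi=0$.

Extend $\phi$ and $\Phi$ $0$-homogeneously, with $\Phi^{ij}P_j\equiv0$, and put $\tilde h=v+P\phi$. Apply Lemma \ref{lem:identity} and \eqref{eq:Y} with $t_0=0$ and $\chi=\chi_0+\dots+\chi_{n-1}$. By scaling, each $\chi_l$ makes the same contribution, while the error terms are bounded independently of $n$. Dividing by $n$ and letting $n\to\infty$ gives
\[
\del_t\del_{\bar t}I[\chi_0|X_{\tilde h}|^2](0)\leq-\int_\bC\chi_0\frac{|\nabla''X_h|^2}{|\del P|^2}\,d\mu .
\]
If the right side vanishes, then $X_h^i=W^{ij}P_j$ by Lemma \ref{lem:alg}(b), and $h-\bar z_iW^{ij}P_j$ is a polynomial by Lemma \ref{lem:alg}(a). Since $h\in\cJ'$, this forces $h=0$. So the right side is a negative definite quadratic form on the finite-dimensional space $\cJ'$.
\end{proof}

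\end{document}
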